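\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\ee}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\nc}{\mathfrak{nc}}
\newcommand{\fr}{\mathfrak{fr}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\con}{{}^\smallfrown}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\fff}{\mathcal{F}}

\begin{document}

\title[Unconditional sequences and free sets]{Unconditional basic sequences and the free set property}
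\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B26, 03E75; Secondary 46B03, 46B15, 03E05, 03E55}

\begin{abstract}
We determine, under GCH, the least density which forces an arbitrary Banach space to contain an unconditional basic sequence: it is the least cardinal with the free set property. More generally, we prove in ZFC that a strong limit cardinal $\ka$ has the free set property if and only if every Banach space of density $\ka$ contains an unconditional basic sequence.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the least cardinal $\nc$ such that every Banach space of density at least $\nc$ contains an infinite unconditional basic sequence. J. Ketonen \cite{Ke} bounded $\nc$ by the $\om$-Erd\H{o}s cardinal $\ka(\om)$. In the other direction, S. A. Argyros and A. Tolias \cite{AT}, building on the work of W. T. Gowers and B. Maurey \cite{GM1}, proved that $\nc>2^{\aleph_0}$. The following problem was raised by P. Dodos, J. Lopez-Abad and S. Todorcevic \cite{DLT} (see also \cite{BLT,Ta}).

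\begin{question}\label{q1}
What is the exact value of $\nc$? In particular, is $\nc\leq\beth_\om$?
\end{question}

They showed that $\nc\leq\beth_\om$ is consistent with GCH, relative to infinitely many strongly compact cardinals. Their proof goes through a polarized partition relation for finite sequences of \emph{pairs}. They also considered the analogues $\nc_{\rm rfl}$, $\nc_{\rm wcg}$ and $\nc_{\rm seq}$ of $\nc$ for reflexive spaces, for weakly compactly generated spaces and for subsequences of long weakly null sequences. Here a weaker principle was enough. A cardinal $\ka$ has the \emph{free set property} if every algebra on $\ka$ with countably many finitary operations has an infinite subset no element of which is generated by the others. Let $\fr$ be the least such cardinal. Then $\nc_{\rm seq}\leq\fr$ by \cite{DLT}. The known lower bounds for these cardinals are $\nc_{\rm rfl}>\aleph_1$ \cite{ALT} and $\nc_{\rm seq}\geq\aleph_\om$ \cite{LT}.

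The free set argument of \cite{DLT} depends on the fact that a functional vanishes on all but countably many terms of a weakly null sequence. No such sequence is available in a general space. Our main result is that the free set property nevertheless governs the problem for all Banach spaces.

\begin{thm}\label{main}
Let $\ka$ be an uncountable strong limit cardinal. The following are equivalent.
\begin{enumerate}
\item $\ka$ has the free set property.
\item Every Banach space of density $\ka$ contains an unconditional basic sequence.
\item Every normalized weakly null sequence of length $\ka$ has an infinite unconditional subsequence.
\item Every Banach space of density at least $\ka$ has an infinite-dimensional separable quotient with an unconditional basis.
\end{enumerate}
\end{thm}

Thus $\nc\leq\beth_\om$ if and only if $\fr\leq\beth_\om$. Under GCH we get a complete answer to Question \ref{q1}. A cardinal invariant which does not exist is given the value $\infty$.

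\begin{cor}\label{gch}
Assume GCH. Then $\nc=\nc_{\rm wcg}=\nc_{\rm rfl}=\nc_{\rm seq}=\fr$.
\end{cor}

The principal step is the following theorem of ZFC. Its proof uses no partition relation and no dichotomy involving $\ell_1$. Instead, the \emph{failure} of unconditionality is used to manufacture vectors which can play the role of a long weakly null sequence.

\begin{thm}\label{upper}
Assume that $\fr$ exists. A Banach space $X$ contains an unconditional basic sequence in each of the following cases.
\begin{enumerate}
\item[(a)] No set of at most $2^{<\fr}$ functionals separates the points of $X$.
\item[(b)] $\fr$ is a strong limit cardinal and $X$ has density at least $\fr$.
\end{enumerate}
\end{thm}

To see that this is optimal we need examples.

\begin{thm}\label{lower}
Let $\ka$ be an infinite cardinal without the free set property. Then there is a reflexive space of density $\ka$ which has a normalized weakly null sequence of length $\ka$ and contains no unconditional basic sequence.
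\end{thm}

A space whose points are separated by $\nu\geq\aleph_0$ functionals has cardinality at most $2^\nu$. So, with no assumption on cardinal arithmetic, we obtain the following.

\begin{cor}\label{zfc}
The cardinal $\nc$ exists if and only if $\fr$ exists, and then
\[ \fr\leq\nc\leq\big(2^{2^{<\fr}}\big)^+ . \]
\end{cor}

Theorem \ref{upper} is proved in \S 3 and \S 4, and Theorem \ref{lower} in \S 5. Theorem \ref{main} and Corollary \ref{gch} are deduced from them in \S 4.3.

\section{Preliminaries}

All Banach spaces are real. A sequence $(x_k)$ of non-zero vectors is an unconditional basic sequence if and only if there is $C$ such that $\|\sum_{k\in F}a_kx_k\|\leq C\|\sum_k a_kx_k\|$ for all finitely supported scalars $(a_k)$ and all sets $F$. A sequence $(x_\al:\al<\ka)$ is \emph{weakly null} if $(f(x_\al))\in c_0(\ka)$ for every functional $f$. A set $t\in[\la]^n$ is identified with its increasing enumeration $(t_0,\dots,t_{n-1})$.

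\subsection{Skolem hulls}

Given a cardinal $\ka$ and a space $X$, we fix a sufficiently large regular $\tau$ and a well-ordering $\lhd$ of $H_\tau$. For objects other than ordinals, ``least'' refers to $\lhd$. For $p\in H_\tau$ and $A\subseteq H_\tau$, let $\Sk_p(A)$ be the set of all elements definable in $(H_\tau,\in,\lhd)$ from $p$, $\ka$ and members of $A$. It is an elementary submodel.

\begin{defn}
A set $B\subseteq\ka$ of order type $\om$ is \emph{$p$-good} if for every $\be\in B$ we have $\be\notin\Sk_p\big(\be\cup(B\setminus\{\be\})\big)$.
\end{defn}

Note that all ordinals below $\be$ are allowed as parameters, and that infinite subsets of $p$-good sets are $p$-good.

\subsection{Good free sets}

The next two facts are essentially known (see \cite[\S 1]{Ko}). We include the short proofs.

\begin{fact}\label{good}
Suppose that $(\al_i)$ is a sequence in $\ka$ with $\al_i\notin\Sk_p(\{\al_j:j>i\})$ for all $i\in\om$. Then there is a $p$-good set. In particular, there is one if $\ka$ has the free set property.
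\end{fact}

\begin{proof}
Let $N_i=\Sk_p(\{\al_j:j\geq i\})$ and $\be_i=\min\big(\ka\cap(N_i\setminus N_{i+1})\big)$. Suppose that some formula defines $\be_i$ from parameters in $N_{i+1}$ and a finite set $s\subseteq\be_i$. The least such $s$ belongs to $N_i$, so it is contained in $N_i\cap\be_i\subseteq N_{i+1}$. This gives $\be_i\in N_{i+1}$, which is false. Hence $\be_i\notin\Sk_p(\be_i\cup N_{i+1})$. The $\be_i$ are distinct, and any increasing subsequence is $p$-good. For the last assertion, consider the algebra of all operations on $\ka$ definable from $p$ and $\ka$.
\end{proof}

\begin{fact}\label{fast}
Let $\ka=\fr$. For every $p$ and every $\varphi:\ka\to\ka$ there is a $p$-good set $B$ such that $\min B>\varphi(0)$, and $\be'>\varphi(\be)$ whenever $\be<\be'$ are in $B$. Moreover, $\ka$ is an uncountable limit cardinal.
\end{fact}

\begin{proof}
Let $B'$ be $(p,\varphi)$-good and let $\be\in B'\cup\{0\}$. The least algebra on $\varphi(\be)+1$ without infinite free sets is definable from $\varphi$ and $\be$. If $B'$ were contained in $\varphi(\be)+1$, then $B'\setminus\{\be\}$ would be free in this algebra. So a tail of $B'$ lies above $\varphi(\be)$, and $B$ is obtained by thinning out $B'$.

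The predecessor function shows that $\ka>\om$. If $\ka=\la^+$, take $\be<\be'$ above $\la$ in a good set. The least surjection from $\la$ onto $\be'$ shows that $\be\in\Sk_p(\la\cup\{\be'\})$, a contradiction.
\end{proof}

\section{Trees of vectors}

In this section $X$ is an arbitrary Banach space, $\la$ is an ordinal, $n\geq1$, and $\ee$ is a rational in $(0,1)$. For $u,t\in[\la]^n$ we write $u\prec t$ if
\[ u_0<t_0<u_1<t_1<\dots<u_{n-1}<t_{n-1}. \]

\begin{defn}\label{tree}
Let $P\subseteq[\la]^n$. A \emph{$(P,\ee)$-tree} in $X$ consists of vectors $b_s$, for non-empty $s\in[\la]^{\leq n}$, and $v_t$, for $t\in P$, such that for every $t\in P$:
\begin{enumerate}
\item[(T1)] $\big\|v_t+\sum_{i<n}b_{(t\rest i)\con t_i}\big\|\geq1$;
\item[(T2)] $\big\|v_t+\sum_{i<n}b_{(t\rest i)\con u_i}\big\|\leq\ee$ whenever $u\in P$ and $u\prec t$.
\end{enumerate}
\end{defn}

So the sum along a branch is large, but it becomes small when every node is replaced by an earlier sibling. On a branch which is free over a functional, that functional cannot detect the replacement. This is the idea of the following proposition.

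\begin{prop}\label{extract}
Let $B\subseteq\ka$ be $p$-good, where $X\in\Sk_p(\emptyset)$. Suppose that for every $\ee$ and every tail $B'$ of $B$ there are disjoint finite sets $r,t\subseteq B'$ and $\la,P\in\Sk_p(r)$ such that $t\in P\subseteq[\la]^n$, for some $n\geq 1$, and $X$ contains a $(P,\ee)$-tree. Then $X$ contains an unconditional basic sequence.
\end{prop}

\begin{proof}
Let $\ee,r,t,\la,P$ be as in the statement. The least $(P,\ee)$-tree belongs to $\Sk_p(r)$. Let $y\in\Sk_p(r\cup t)$ be the vector which appears in (T1) for this tree and this $t$. We claim that
\begin{equation}\label{null}
|f(y)|\leq\ee\|f\|\quad\text{for every } f\in X^*\cap\Sk_p(B\setminus t).
\end{equation}
Fix $f$ and $\delta>0$. For $i<n$ let $J_i$ be a rational interval of length at most $\delta$ containing $f(b_{(t\rest i)\con t_i})$. Recursively, let $u_i$ be the least $\xi<\la$, greater than $t_{i-1}$ if $i>0$, such that
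\[ (u_0,\dots,u_{i-1},\xi,t_{i+1},\dots,t_{n-1})\in P\quad\text{and}\quad f(b_{(t\rest i)\con\xi})\in J_i. \]
The ordinal $t_i$ satisfies these conditions, so $u_i\leq t_i$. All the parameters lie in $\Sk_p(t_i\cup(B\setminus\{t_i\}))$, so $u_i\neq t_i$. Thus $u\in P$ and $u\prec t$. By (T2), $|f(y)|\leq\ee\|f\|+n\delta$, and \eqref{null} follows.

Since $\|y\|\geq1$, inequality \eqref{null} survives normalization. Hence there are pairwise disjoint finite sets $F_k\subseteq B$ and unit vectors $y_k\in\Sk_p(F_k)$, $k\in\om$, such that $|f(y_k)|\leq2^{-k-2}\|f\|$ for all $f\in X^*\cap\Sk_p(B\setminus F_k)$. We now finish as in \cite[\S 4.2]{DLT}. Let $(a_k)$ be finitely supported rational scalars and let $S\subseteq\om$ be finite. The least norming functional of $\sum_{k\in S}a_ky_k$ belongs to $\Sk_p(B\setminus F_k)$ for every $k\notin S$. Therefore
\[ \Big\|\sum_{k\in S}a_ky_k\Big\|\leq\Big\|\sum_k a_ky_k\Big\|+\frac12\max_k|a_k|. \]
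Taking singletons for $S$ gives $\max_k|a_k|\leq2\|\sum_k a_ky_k\|$. So $(y_k)$ is unconditional, with $C=2$.
\end{proof}

We call $P\subseteq[\la]^n$ a \emph{box} if $P=I_0\times\dots\times I_{n-1}$, where the \emph{sides} $I_0<\dots<I_{n-1}$ are non-empty intervals partitioning $\la$. In a box, $u\prec t$ simply means that $u_i<t_i$ for all $i$, and only the vectors $b_s$ with $s\in I_0\times\dots\times I_{|s|-1}$ matter. Consequently a tree over a box can be \emph{pruned}: if at each node we keep some of the immediate successors and re-enumerate them increasingly, then (T1) and (T2) persist. In particular, a tree over a box yields a tree over any box with the same number of sides whose order types are no larger.

The next lemma converts a failure of unconditionality into a tree.

\begin{lem}\label{reflect}
Let $P\subseteq[\la]^n$, let $c_0,\dots,c_{n-1}$ be rationals, and let $v$ and $z_\xi$ $(\xi<\la)$ be vectors in $X$ such that
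\begin{equation}\label{cond}
\|v\|\geq1\quad\text{and}\quad\Big\|v+\sum_{i<n}c_iz_{u_i}\Big\|\leq\ee\ \text{ for all } u\in P.
\end{equation}
Suppose that for each $\xi<\la$ we are given an elementary submodel $M_\xi$ of $H_\tau$ such that $X,\la,P,(z_\eta:\eta<\xi)\in M_\xi$, $\xi\subseteq M_\xi$, and $f(z_\xi)=0$ for all $f\in X^*\cap M_\xi$. Suppose also that one of the following holds.
\begin{enumerate}
\item[(i)] $\la\subseteq M_\xi$ for every $\xi<\la$.
\item[(ii)] $P$ is a box, and the order types of its sides $I_k$ are regular cardinals $\mu_0<\dots<\mu_{n-1}$. For $k<n-1$ and $\xi\in I_k$, the vector $z_\xi$ lies in a subspace $Y\in M_\xi$ with $|Y^*|<\mu_{k+1}$.
\end{enumerate}
Then $X$ contains a $(P,\ee)$-tree.
\end{lem}

\begin{proof}
For $s\in[\la]^k$ with $k\leq n$, let $P_s$ be the set of $t\in P$ with $t\rest k=s$. An \emph{$s$-tree} consists of vectors $b_{s'}$, for the proper end-extensions $s'\in[\la]^{\leq n}$ of $s$, and $v_t$, for $t\in P_s$, such that for all $t\in P_s$
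\begin{gather}
\Big\|v_t+\sum_{k\leq i<n}b_{(t\rest i)\con t_i}\Big\|\geq1,\label{s1}\\
\Big\|v_t+\sum_{i<k}c_iz_{u_i}+\sum_{k\leq i<n}b_{(t\rest i)\con u_i}\Big\|\leq\ee\quad\text{if } u\in P \text{ and } u\prec t.\label{s2}
\end{gather}
A $\emptyset$-tree is a $(P,\ee)$-tree. We show by downward induction on $k$ that $s$-trees exist. For $k=n$ we take $v_s=v$ when $s\in P$.

Let $k<n$, let $s\in[\la]^k$, and let $\xi<\la$ lie above $s$. Given an $s\con\xi$-tree and $t\in P_{s\con\xi}$, write $w_t=v_t+\sum_{k<i<n}b_{(t\rest i)\con t_i}$.

\begin{claim}\label{kill}
There is an $s\con\xi$-tree in which every $w_t$ has a norming functional vanishing at $z_\xi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{kill}]
We may assume that $P_{s\con\xi}\neq\emptyset$. The definition of an $s\con\xi$-tree mentions $z_\eta$ only for $\eta<\xi$, so all its parameters are in $M_\xi$. By the inductive hypothesis and elementarity, $M_\xi$ contains such a tree together with a family $(g_t)$ of norming functionals for the vectors $w_t$. If (i) holds, or if $k=n-1$, then every $t\in P_{s\con\xi}$ is in $M_\xi$. Hence $g_t\in M_\xi$ and $g_t(z_\xi)=0$.

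Suppose that (ii) holds and $k<n-1$. Then $\xi\in I_k$; let $Y$ be as in (ii). Label each $t\in P_{s\con\xi}$ by $g_t\rest Y$. For $i=n-1,\dots,k+1$ in turn, give each node of length $i$ a label shared by $\mu_i$ of its immediate successors, and discard the other successors. This is possible because $\mu_i$ is regular and exceeds $|Y^*|$. After re-enumeration we have an $s\con\xi$-tree whose norming functionals all agree on $Y$. By elementarity, such a tree and such a family of functionals exist in $M_\xi$. One of these functionals belongs to $M_\xi$, and so it vanishes at $z_\xi$. As $z_\xi\in Y$, they all do.
\end{proof}

Take such a tree for each $\xi$, form their union, and set $b_{s\con\xi}=c_kz_\xi$. For $t\in P_{s\con\xi}$ we have $\|w_t+c_kz_\xi\|\geq\|w_t\|\geq1$, which is \eqref{s1} for $s$. Since $b_{s\con u_k}=c_kz_{u_k}$, inequality \eqref{s2} for $s$ is the same as \eqref{s2} for $s\con\xi$.
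\end{proof}

\section{Banach space implications}

In \S 4.1 and \S 4.2 we let $\ka=\fr$ and assume, towards a contradiction, that $X$ has no unconditional basic sequence. We use this assumption in the following form.

\begin{enumerate}
\item[$(\ast)$] If $(x_\be:\be\in B)$ is an infinite family of unit vectors and $\ee\in(0,1)$, then there are disjoint finite sets $r$ and $t=(t_0,\dots,t_{n-1})$ in $B$, a rational combination $v$ of $(x_\be:\be\in r)$ and rationals $c_i$ such that $\|v\|\geq1$ and $\|v+\sum_{i<n}c_ix_{t_i}\|\leq\ee$.
\end{enumerate}
Necessarily $n\geq1$.

\subsection{Proof of Theorem \ref{upper}(a)}

Recursively choose, for $\be<\ka$, an elementary submodel $M_\be$ of cardinality $2^{<\ka}$ and a unit vector $x_\be$ annihilated by $X^*\cap M_\be$. We require $M_\be$ to contain as elements $X$, $(x_\ga:\ga<\be)$, all $\la<\ka$, and all subsets of $[\la]^n$ for $\la<\ka$ and $n\in\om$. Let $p=(X,(x_\be))$ and let $B$ be $p$-good.

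Given $\ee$ and a tail $B'$ of $B$, apply $(\ast)$ to $(x_\be:\be\in B')$. Pick $\la\in B'$ above $r\cup t$ and set
\[ P=\Big\{u\in[\la]^n:\Big\|v+\sum_{i<n}c_ix_{u_i}\Big\|\leq\ee\Big\}. \]
Then $t\in P\in\Sk_p(r\cup\{\la\})$. By Lemma \ref{reflect}(i) there is a $(P,\ee)$-tree. Proposition \ref{extract} now gives a contradiction. \qed

\subsection{Proof of Theorem \ref{upper}(b)}

Now we can annihilate only fewer than $\ka$ functionals at a time, so the models cannot contain every possible $P$. We get around this by passing to a box.

\begin{lem}\label{boxes}
Let $0<\al_0<\al_1<\cdots$ be ordinals below $\ka$ and let $\ee\in(0,1)$ be rational. Then, for some $n\geq1$, the space $X$ contains a $(P,\ee)$-tree, where
\[ P=[0,\al_0)\times[\al_0,\al_1)\times\dots\times[\al_{n-2},\al_{n-1}). \]
\end{lem}

\begin{proof}
Choose infinite regular cardinals $\la_i$ with $\al_i\leq\la_i<\ka$ so that the sequence $(\la_i)$ is either constant (the \emph{bounded case}) or strictly increasing and cofinal in $\ka$ (the \emph{cofinal case}).

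For $\be<\ka$ let $\nu_\be=2^{|\be|+\aleph_0}$ and $\theta_\be=2^{(2^{\nu_\be})^+}<\ka$. Fix a closed subspace $Y_\be$ of $X$ of density $(2^{\nu_\be})^+$. Then $|Y_\be^*|\leq\theta_\be$, and no set of $\nu_\be$ functionals separates the points of $Y_\be$. Recursively choose an elementary submodel $M_\be$ of cardinality $\nu_\be$ and a unit vector $x_\be\in Y_\be$ annihilated by $X^*\cap M_\be$. We require $M_\be$ to contain as elements $X$, $Y_\be$, $(\la_i)$, $(x_\ga:\ga<\be)$ and all subsets of $\be$.

In the bounded case let $\varphi(\be)=\max\{\theta_\be,\la_0^+\}$. In the cofinal case let $\varphi(\be)$ be the least $\la_i$ above this maximum. Let $B$ be given by Fact \ref{fast} for $\varphi$ and $p=(X,(x_\be))$. Apply $(\ast)$ to $(x_\be:\be\in B)$ and set
\[ Q=\Big\{u\in[\ka]^n:\Big\|v+\sum_{i<n}c_ix_{u_i}\Big\|\leq\ee\Big\}, \]
so that $t\in Q\in\Sk_p(r)$. Let $\mu_0=\la_0$. Let $\mu_{i+1}=\la_0$ in the bounded case and $\mu_{i+1}=\varphi(t_i)$ in the cofinal case. In the latter case the $\mu_i$ are strictly increasing terms of the sequence $(\la_i)$. In both cases $\la_i\leq\mu_i<t_i$. Put $t_{-1}=\la_0^+<t_0$.

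We recursively choose sets $A_i\subseteq(t_{i-1},t_i)$ of order type $\mu_i$ such that
\[ A_0\times\dots\times A_i\times\{t_{i+1}\}\times\dots\times\{t_{n-1}\}\subseteq Q. \]
At step $i$, let $N=\Sk_p(t_i\cup(B\setminus\{t_i\}))$. If $i>0$, then $2^{|t_{i-1}|}<t_i$, so every subset of $t_{i-1}$ belongs to $N$. Hence $N$ contains $A_0,\dots,A_{i-1}$, and also the set
\[ A=\{\zeta>t_{i-1}:A_0\times\dots\times A_{i-1}\times\{\zeta\}\times\{t_{i+1}\}\times\dots\times\{t_{n-1}\}\subseteq Q\}. \]
We have $t_i\in A$, so $t_i$ is definable from $A$ and the order type of $A\cap t_i$. Since $t_i\notin N$, this order type is $t_i$. Let $A_i$ consist of the first $\mu_i$ elements of $A$.

Let $P'\subseteq[\la]^n$ be the box whose sides have order types $\mu_0,\dots,\mu_{n-1}$, and let $h:\la\to\bigcup_i A_i$ be the increasing bijection. The vectors $z_\xi=x_{h(\xi)}$ satisfy \eqref{cond} for $P'$. The model $M_{h(\xi)}$ contains $\la$, $P'$ and the set $h[\xi]\subseteq h(\xi)$. Hence it contains $(z_\eta:\eta<\xi)$, and it includes $\xi$. In the bounded case $\la<\la_0^+<h(\xi)$, so condition (i) of Lemma \ref{reflect} holds. In the cofinal case $|Y_{h(\xi)}^*|\leq\theta_{t_k}<\mu_{k+1}$ whenever $h(\xi)\in A_k$ and $k<n-1$, so condition (ii) holds. Thus there is a $(P',\ee)$-tree. Since $\mu_i\geq\al_i$, it can be pruned to a $(P,\ee)$-tree.
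\end{proof}

To finish, take a new set $B$ which is $p$-good for $p=X$. Given $\ee$ and a tail of $B$, enumerate the tail as $t_0<\al_0<t_1<\al_1<\cdots$ and apply Lemma \ref{boxes}. The resulting box contains $(t_0,\dots,t_{n-1})$ and is definable from $r=\{\al_0,\dots,\al_{n-1}\}$. Again Proposition \ref{extract} gives a contradiction. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{gch}}

Assume (1) of Theorem \ref{main}. Then (2) follows from Theorem \ref{upper}(b) if $\fr=\ka$. It follows from Theorem \ref{upper}(a) if $\fr<\ka$, since then $2^{2^{<\fr}}<\ka$. That (1) implies (3), for every cardinal $\ka$, is proved in \cite[\S 4.2]{DLT}.

If $X^*$ contains an unconditional basic sequence, then $X$ has a separable quotient with an unconditional basis (\cite{HJ}; see \cite[\S 4]{DLT}). The density of $X^*$ is at least that of $X$, so (2) implies (4). If (1) fails, then the space of Theorem \ref{lower} refutes (2) and (3), and its dual refutes (4). This proves Theorem \ref{main}.

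By Theorem \ref{lower}, all four invariants in Corollary \ref{gch} are at least $\fr$. If $\fr$ exists and GCH holds, then $\fr$ is a strong limit by Fact \ref{fast}, and Theorem \ref{main} gives the reverse inequalities. \qed

\section{Proof of Theorem \ref{lower}}

Fix an infinite cardinal $\ka$ without the free set property. The construction uses the coding of Maurey and Rosenthal \cite{MR} and the method of Schlumprecht \cite{Sc} and Gowers and Maurey \cite{GM1}, in the mixed Tsirelson form of \cite{AT}. As in \cite{ALT,LT}, a code records only the isomorphism type of a finite configuration. So we must control all isomorphic copies of a special functional at once. We do this by making a suitable semigroup act on the space, in the spirit of \cite{GM2}. The definition of the semigroup and the final passage to a diagonal subspace are modelled on \cite{DFJP,AF}.

\subsection{Closed sets and their isomorphisms}

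Let $(F_m)$ enumerate the functions $[\ka]^{<\om}\to\ka$ in $\Sk_\emptyset(\emptyset)$. Put $G(\emptyset)=\emptyset$ and, for non-empty finite $s\subseteq\ka$,
\[ G(s)=\{F_m(t):m\leq|s|,\ t\subseteq s\}\cap\min s. \]
Call $D\subseteq\ka$ \emph{closed} if $G(s)\subseteq D$ for all finite $s\subseteq D$. Intersections of closed sets are closed.

\begin{fact}\label{closed}
Every finite set is contained in a finite closed set. There is no infinite strictly decreasing sequence of closed sets.
\end{fact}

\begin{proof}
Given a finite set $a$, let $\ga_k$ be the largest element of the finite set $a\cup\bigcup\{G(s):s\subseteq\{\ga_0,\dots,\ga_{k-1}\}\}$ which has not yet been listed. Since $G(s)\subseteq\min s$, the $\ga_k$ decrease. So the process stops, and it has then listed a closed set containing $a$.

Suppose that $D_0\supsetneq D_1\supsetneq\cdots$ are closed, and pick $\al_i\in D_i\setminus D_{i+1}$. Passing to a subsequence, we may assume that $(\al_i)$ increases. There is no $\emptyset$-good set, since it would be free in the least algebra on $\ka$ without infinite free sets. By Fact \ref{good}, $\al_i=F_m(t)$ for some $i$, $m$ and finite $t\subseteq\{\al_j:j>i\}$. Then $\al_i\in G(s)$ for a large enough finite $s\subseteq\{\al_j:j>i\}\subseteq D_{i+1}$, a contradiction.
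\end{proof}

Let $\Pi^*$ be the set of increasing bijections $\pi$ between closed sets such that $\pi[G(s)]=G(\pi[s])$ for all finite $s\subseteq\dom\pi$. Let $\Pi$ consist of the finite members of $\Pi^*$. Both sets are closed under inverses, compositions and restrictions to closed sets. Identifying maps with their graphs, we see that $\Pi^*$ is a compact subset of $2^{\ka\times\ka}$.

A \emph{matrix} is a finitely supported function $\phi:\ka\times\ka\to\mathbb R$. It defines a continuous function on $\Pi^*$ by $\phi(\pi)=\sum_{\be\in\dom\pi}\phi(\be,\pi\be)$. Let
\[ \Phi(a,b)=a^{1/3}b^{2/3}+a^{2/3}b^{1/3}. \]
We call $\phi$ \emph{dominated} if there is a finitely supported positive measure $\mu$ on $\ka$, of mass at most $2$, with $|\phi(\be,\ga)|\leq\Phi(\mu\{\be\},\mu\{\ga\})$ for all $\be,\ga$.

\begin{lem}\label{tame}
Every sequence $(\phi_k)$ of dominated matrices has a subsequence which converges pointwise on $\Pi^*$.
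\end{lem}

\begin{proof}
Let $\mathcal B$ be the algebra of subsets of $\ka$ generated by the closed sets, and let $K$ be its Stone space. By Fact \ref{closed}, each ultrafilter $U\in K$ contains a smallest closed set $N_U$, and $N_U$ determines $U$. In a non-empty subset of $K$, any $U$ with $N_U$ minimal is isolated. So $K$ is scattered. Therefore every Radon measure on $K$ is purely atomic, and the ball of $C(K)^*$ is weak* sequentially compact because $C(K)$ is an Asplund space (see \cite{FHHMZ}).

Let $\mu_k$ witness that $\phi_k$ is dominated. Passing to a subsequence, assume that $\mu_k\to\mu$ weak* in $C(K)^*$. For $\pi\in\Pi^*$ consider the signed measures
\[ \rho_k^\pi=\sum_{\be\in\dom\pi}\phi_k(\be,\pi\be)\,\delta_\be . \]
If $A\in\mathcal B$ and $A\subseteq\dom\pi$, then $\pi[A]\in\mathcal B$, and H\"older's inequality gives
\begin{equation}\label{holder}
|\rho_k^\pi|(A)\leq\Phi\big(\mu_k(A),\mu_k(\pi[A])\big)\leq4.
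\end{equation}
Let $\Sigma$ be the set of those members of $\Pi^*$ whose domain and range are both of the form $N_U$ with $U$ an atom of $\mu$. There is at most one increasing bijection between two sets of ordinals, so $\Sigma$ is countable. Pass to a subsequence along which $(\rho_k^\sigma)$ converges weak* for every $\sigma\in\Sigma$.

Let $\pi\in\Pi^*$, let $\rho$ and $\rho'$ be weak* cluster points of $(\rho_k^\pi)$, and let $U$ be an atom of one of them. Then $\dom\pi\in U$, and $\pi$ carries $U$ to an ultrafilter $U'$ with $N_{U'}=\pi[N_U]$. Pass to the limit in \eqref{holder} and let $A$ shrink along $U$. We get $\Phi(\mu\{U\},\mu\{U'\})>0$, and hence $\sigma=\pi\rest N_U$ belongs to $\Sigma$. The restriction of $\rho_k^\pi$ to the clopen set given by $N_U$ is $\rho_k^\sigma$, so $\rho\{U\}=\rho'\{U\}$. It follows that $\rho=\rho'$. Thus $\phi_k(\pi)=\rho_k^\pi(K)$ converges.
\end{proof}

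\subsection{A semigroup of operators}

For $d\in\om$ let $p_d=2+1/(d+1)$, and let $q_d$ be the conjugate exponent. We regard $\pi\in\Pi$ as the operator on $c_{00}(\ka)$ which sends $e_\be$ to $e_{\pi\be}$ for $\be\in\dom\pi$, and to $0$ otherwise. For $r\in\om$, let $\ttt_r$ be the set of finite rational combinations $T=\sum_{\pi\in\Pi}a_\pi\pi$ such that
\[ \sum|a_\pi|\leq2^r\quad\text{and}\quad\|T:\ell_{q_d}(\ka)\to\ell_{q_d}(\ka)\|\leq2^{-r}\ \text{ for all } d. \]
Then $\pm\Pi\subseteq\ttt_0$ and $\ttt_r\ttt_{r'}\subseteq\ttt_{r+r'}$. So $\ttt=\bigcup_r\ttt_r$ is a semigroup.

For a matrix $\phi$ put $\phi(T)=\sum_{\be,\ga}\phi(\be,\ga)(Te_\be)(\ga)$ and $|\phi|_r=\sup_{T\in\ttt_r}|\phi(T)|$. Clearly
\begin{equation}\label{semi}
|\phi|_0=\sup_{\pi\in\Pi}|\phi(\pi)|,\qquad|\phi|_r\leq2^r|\phi|_0,\qquad\lim_r|\phi|_r=0.
\end{equation}
The matrix $(u\otimes v)(\be,\ga)=u(\be)v(\ga)$ satisfies $(u\otimes v)(T)=\langle Tu,v\rangle$.

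\begin{lem}\label{cauchy}
If $|\phi_k|_r\leq1$ for all $k$ and $r$, then $(\phi_k)$ has a subsequence which converges pointwise on $\Pi^*$.
\end{lem}

\begin{proof}
Fix $k$, $r$ and a finite closed set $D$ such that $\phi_k$ is supported by $D\times D$. We take polars in the duality between operators on $\mathbb R^D$ and matrices supported by $D\times D$. Let $A$ be the absolutely convex hull of $\{\pi\in\Pi:\pi\subseteq D\times D\}$. Let $C$ be the set of operators which are contractions on every $\ell_{q_d}(D)$.

The polar $C^\circ$ is the closed convex hull of the matrices $u\otimes v$ with $\|u\|_{q_d}\leq1$ and $\|v\|_{p_d}\leq1$ for some $d$. Such a matrix is dominated, by $\mu=|u|^{q_d}+|v|^{p_d}$. Since $\Phi$ is concave and continuous, all members of $C^\circ$ are dominated. Members of $A^\circ$ are bounded by $1$ on $\Pi^*$, because $\pi\cap(D\times D)\in\Pi$ for every $\pi\in\Pi^*$.

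Each element of $2^rA\cap2^{-r}C$ is a limit of elements of $\ttt_r$: shrink it slightly, and then approximate its coefficients by rationals. Hence, $C^\circ$ being compact,
\[ \phi_k\in(2^rA\cap2^{-r}C)^\circ\subseteq2^{-r}A^\circ+2^rC^\circ. \]
So $\phi_k$ is uniformly within $2^{-r}$, on $\Pi^*$, of $2^r$ times a dominated matrix. Apply Lemma \ref{tame} for each $r$ and diagonalize.
\end{proof}

\subsection{The space $Z$}

Let $m_1=8$, $n_j=m_j^{2m_j}$ and $m_{j+1}=n_j^2$. Vectors and functionals will be elements of $c_{00}(\om\times\ka)$, with the usual pairing. We write $x(d)\in c_{00}(\ka)$ for the $d$-th \emph{level} of $x$, and $\ran x$ for the smallest interval containing every $d$ with $x(d)\neq0$. The relation $x<y$, and the words ``successive'' and ``block sequence'', refer to these ranges. For an interval $E\subseteq\om$, $Ex$ is the restriction of $x$ to $E\times\ka$. An operator $T\in\ttt$ acts on a functional level by level. Setting $f\otimes x=\sum_df(d)\otimes x(d)$, we have
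\[ (f\otimes x)(T)=(Tf)(x). \]

A \emph{string} is a tuple $(j;(E_i,f_i)_{i=1}^k)$, where $j$ is odd, $k\geq0$, the sets $E_1<\dots<E_k$ are finite non-empty intervals, and each $f_i$ is rational-valued with $\ran f_i\subseteq E_i$. Two strings are \emph{similar} if they have the same $j$, $k$ and intervals, and some $\pi\in\Pi$, whose domain contains the supports of all levels of the $f_i$, carries each $f_i$ to the corresponding functional of the second string. By Fact \ref{closed}, this is an equivalence relation with countably many classes. So we can assign to every string an even integer, its \emph{code}, in such a way that:
\begin{itemize}
\item two strings have the same code if and only if they are similar;
\item the code exceeds $j$, the codes of all proper initial segments, and (if $k>0$) the number $\max E_k$.
\end{itemize}

Let $W_j$ $(j\in\om)$ and $W=\bigcup_jW_j$ be the smallest sets with the following properties.
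\begin{enumerate}
\item[(W1)] $W_0$ contains every rational-valued $f$ which is supported by one level $d$ and satisfies $\|f(d)\|_{q_d}\leq1$.
\item[(W2)] If $j\geq2$ is even, $0\leq k\leq n_j$ and $f_1<\dots<f_k$ are in $W$, then $m_j^{-1}\sum_if_i\in W_j$.
\item[(W3)] Suppose that the string $(j;(E_i,f_i)_{i=1}^{n_j})$ is \emph{special}, that is, $f_i\in W_{l_i}$ for each $i$, where $l_i$ is the code of its initial segment of length $i-1$. Then $m_j^{-1}ET\sum_if_i\in W_j$ for every interval $E$ and every $T\in\ttt$.
\end{enumerate}
By induction on the construction, each $W_j$ is closed under $\ttt$ and under restrictions to intervals, and $\|f(d)\|_{q_d}\leq1$ for all $f\in W$. Moreover, for $l\geq1$, each $g\in W_l$ is $m_l^{-1}$ times a sum of at most $n_l$ successive members of $W$.

Let $Z$ be the completion of $c_{00}(\om\times\ka)$ under $\|x\|=\sup_{f\in W}|f(x)|$. The levels form a bimonotone Schauder decomposition of $Z$ into the spaces $\ell_{p_d}(\ka)$. Writing $\|x\|_1=\sum_d\|x(d)\|_{p_d}$, we have $|g(x)|\leq\|x\|_1/m_l$ for $g\in W_l$, $l\geq 1$. By (W2),
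\begin{equation}\label{low}
\Big\|\sum_{i=1}^kx_i\Big\|\geq\frac1{m_j}\sum_{i=1}^k\|x_i\|\quad\text{if $j$ is even, $k\leq n_j$ and } x_1<\dots<x_k.
\end{equation}

\subsection{Upper estimates}

The estimates of this subsection are of a standard kind. Since we shall iterate them, we need a version with no loss in the constants.

Let $x_1<\dots<x_n$ have norm at most $1$. For an interval $I$ of indices write $x_I=\sum_{i\in I}x_i$. Let $l\geq1$ and $g=m_l^{-1}\sum_kg_k\in W_l$, and put $I_k=\{i\in I:\ran x_i\subseteq\ran g_k\}$. The range of $g_k$ meets the ranges of at most two further $x_i$ with $i\in I$. So
\begin{equation}\label{split}
|g(x_I)|\leq\frac1{m_l}\Big(2n_l+\sum_k\|x_{I_k}\|\Big).
\end{equation}

A vector $x$ is \emph{$j$-bounded} if $\|x\|\leq1$ and $|g(x)|\leq1/m_l$ whenever $g\in W_l$ and $1\leq l<j$. It is \emph{$j$-exact} if, in addition, $|g(x)|\leq1/m_j$ whenever $g\in W_l$ and $l>j$. A sequence $x_1<\dots<x_n$ is \emph{rapidly increasing} if there are $j_1<\dots<j_n$ such that $x_i$ is $j_i$-bounded and $\sum_{i'<i}\|x_{i'}\|_1\leq m_{j_i}$. For such a sequence,
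\begin{equation}\label{ris}
|g(x_I)|\leq2+|I|/m_l\qquad(g\in W_l,\ l\geq1).
\end{equation}
Indeed, each term with $j_i>l$ contributes at most $1/m_l$. The last term with $j_i\leq l$ contributes at most $1$, and so do all its predecessors together.

\begin{lem}\label{basic}
Let $j\geq2$ and $\theta\geq m_j^{-2}$, and let $x$ be the sum of a rapidly increasing sequence $(x_i)_{i=1}^{n_j}$. Suppose that $|g(x_I)|\leq3+\theta|I|$ for all intervals $I$ and all $g\in W_l$ with $l\geq j$. Then $\|x\|\leq(\theta+m_j^{-3})n_j$, and
\[ |g(x)|\leq(\theta/m_l+m_j^{-3})n_j\qquad(g\in W_l,\ 1\leq l<j). \]
\end{lem}

\begin{proof}
Let $\theta_s=\max\{\theta,2^{-s}\}$. We show by induction on $s$ that $\|x_I\|\leq m_j^{s+1}+\theta_s|I|$ for all $I$. This is trivial for $s=0$. If it holds for $s$, then \eqref{split} gives
\[ |g(x_I)|\leq m_j^{s+2}+\theta_s|I|/m_l\qquad(g\in W_l,\ 1\leq l<j). \]
For $g\in W_0$ we have $|g(x_I)|\leq1$, and the remaining $g$ are covered by the hypothesis. This proves the assertion for $s+1$. Now take $s=m_j$, for which $\theta_s=\theta$ and $m_j^{s+2}\leq n_jm_j^{-3}$.
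\end{proof}

\begin{lem}\label{exact}
Let $j\geq2$ and let $x_1<\dots<x_{n_j}$ have norm at most $1$.
\begin{enumerate}
\item[(a)] The vector $\frac1{3n_j}\sum_ix_i$ is $j$-bounded.
\item[(b)] If the sequence is rapidly increasing, then $\frac{m_j-1}{n_j}\sum_ix_i$ is $j$-exact.
\end{enumerate}
Moreover, the span of any infinite block sequence contains a $j$-bounded vector of norm at least $1/6$, and $Z$ is reflexive.
\end{lem}

\begin{proof}
Part (a) follows from \eqref{split}. For (b), inequality \eqref{ris} allows us to apply Lemma \ref{basic} with $\theta=1/m_j$. Since $(1-1/m_j)(1+1/m_j)\leq1$, the vector is $j$-bounded. For $g\in W_l$ with $l>j$, inequality \eqref{ris} gives the bound $3m_j/n_j\leq1/m_j$.

Suppose that, in the span of a block sequence, all vectors as in (a) have norm less than $1/6$. By iteration, averages of $n_j^s$ successive unit vectors of this span have norm at most $2^{-s}$. For $s=m_l$, with $l>j$ even, this contradicts \eqref{low}.

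By \eqref{low}, the decomposition of $Z$ is boundedly complete. If it were not shrinking, some $z^*\in Z^*$ would be at least $1$ on all terms of a normalized block sequence. By (a), there would be arbitrarily long rapidly increasing sequences on whose terms $z^*\geq1/3$. By (b), $\|z^*\|\geq(m_j-1)/3$ for all $j\geq 2$, which is absurd. A space with a shrinking, boundedly complete decomposition into reflexive spaces is reflexive \cite{Sa}.
\end{proof}

\subsection{Block sequences are conditional}

\begin{prop}\label{noblock}
No infinite block sequence in $Z$ is unconditional.
\end{prop}

\begin{proof}
By Lemma \ref{exact}, any block sequence has a further block sequence $(z_k)$ such that $z_k$ is $k$-bounded and $\|z_k\|\geq1/6$. It suffices to show that $(z_k)$ is not unconditional. Choose $h_k\in W$ with $\ran h_k\subseteq\ran z_k$ and $h_k(z_k)\geq1/7$. Since $W$ is closed under $\ttt$, we have $|h_k\otimes z_k|_r\leq1$ for all $r$. By Lemma \ref{cauchy}, we may assume that $(h_k\otimes z_k)$ converges pointwise on $\Pi^*$. Put
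\[ x_k=\frac{z_{2k}-z_{2k+1}}2,\qquad x_k^+=\frac{z_{2k}+z_{2k+1}}2,\qquad g_k=\frac{h_{2k}+h_{2k+1}}{m_2}\in W. \]
Then $g_k(x_k^+)\geq c:=1/(7m_2)$, while the matrices $\psi_k=g_k\otimes x_k$ tend to $0$ pointwise on $\Pi^*$. For $y=\sum a_kx_k$ write $y^+=\sum a_kx_k^+$. The vectors $y$ and $y^+$ differ only in the signs of their coefficients with respect to $(z_k)$.

\begin{claim}\label{pair}
For every even $j\geq 2$ there are a $j$-exact vector $y$ in the span of $(x_k)$, with $\min\ran y$ as large as we wish, and $f\in W_j$ with $\ran f\subseteq\ran y$, such that
\[ f(y^+)\geq c/2\quad\text{and}\quad|(Tf)(y)|\leq2/n_j\ \text{ for all } T\in\ttt. \]
\end{claim}

\begin{proof}[Proof of Claim \ref{pair}]
We use repeated averages (compare \cite{AMT}). A \emph{triple} $(y,f,w)$ consists of a vector $y$ in the span of $(x_k)$, a functional $f\in W$ with $\ran f\subseteq\ran y$, and a finitely supported positive measure $w$ on $\om$ of mass at most $1$, such that $f\otimes y=\sum_kw\{k\}\psi_k$. Triples are \emph{successive} if both their vectors and the supports of their measures are successive. An infinite sequence of successive triples $(y_i,f_i,w_i)$ is \emph{admissible} if each $y_i$ is $i$-bounded and $\liminf_i f_i(y_i^+)\geq c$. The sequence $(x_k,g_k,\delta_k)$ is admissible, and subsequences of admissible sequences are admissible.

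Let $j$ be even, and take $n_j$ successive triples whose vectors are rapidly increasing. Their \emph{$j$-average} is the triple
\[ y=\frac{m_j-1}{n_j}\sum_iy_i,\qquad f=\frac1{m_j}\sum_if_i,\qquad w=\frac{m_j-1}{m_jn_j}\sum_iw_i. \]
Here $y$ is $j$-exact and $f\in W_j$. The number $f(y^+)$ and the matrix $f\otimes y$ are $1-1/m_j$ times the averages of the $f_i(y_i^+)$ and of the $f_i\otimes y_i$ respectively.

Let $\fff$ be a non-empty hereditary family of finite subsets of $\om$ with no infinite increasing chain. We show that some admissible sequence satisfies
\begin{equation}\label{small}
\lim_i\,\sup_{F\in\fff}w_i(F)=0.
\end{equation}
The proof is by induction on the rank of $\fff$ under reverse inclusion. The case $\fff=\{\emptyset\}$ is trivial. Otherwise, for $a\in\om$ let
\[ \fff_a=\{\emptyset\}\cup\bigcup_{k\leq a}\{F\subseteq(a,\om):F\cup\{k\}\in\fff\}. \]
The rank of a finite union of hereditary families is the maximum of their ranks, so $\fff_a$ has smaller rank than $\fff$. Given an even $j$, choose $n_j$ triples one after another. Take each of them far out in an admissible sequence satisfying \eqref{small} for $\fff_a$, where $a$ bounds the supports of the measures already chosen. We can arrange that the triples are successive and start as late as we wish, that their vectors are rapidly increasing, that $f_i(y_i^+)\geq c-1/j$, and that $w_i$ is supported above $a$ and is at most $1/n_j$ on members of $\fff_a$. For $F\in\fff$, the first $w_i$ whose support meets $F$ gives it mass at most $1$, and each later one gives it mass at most $1/n_j$. So the $j$-average satisfies $w(F)\leq2/n_j$. Successive such averages, for $j=2,4,\dots$, form the required sequence.

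For $\eta>0$, apply this to the family of finite sets $F$ for which some $\pi\in\Pi^*$ satisfies $|\psi_k(\pi)|\geq\eta$ for all $k\in F$. This family has no infinite increasing chain, because $\Pi^*$ is compact and the $\psi_k$ are continuous and tend to $0$ pointwise. As $|\psi_k|_0\leq1$, we obtain an admissible sequence with $\limsup_i|f_i\otimes y_i|_0\leq\eta$. Diagonalizing over $\eta$, we obtain one with $|f_i\otimes y_i|_0\to0$.

The numbers $|f_i\otimes y_i|_r$ are at most $1$. By \eqref{semi}, they tend to $0$ in $i$ for each $r$, and in $r$ for each $i$. A gliding hump argument yields a subsequence such that $\sum_i|f_i\otimes y_i|_r\leq2$ for every $r$, and $f_i(y_i^+)\geq2c/3$ for every $i$. The $j$-average of $n_j$ sufficiently late and sparse terms of this subsequence is as required.
\end{proof}

Fix an odd $j\geq3$. Recursively build a special string $(j;(E_i,f_i)_{i=1}^{n_j})$ by applying Claim \ref{pair} to the current code $l_i$, obtaining $(y_i,f_i)$, and setting $E_i=\ran y_i$. Since $\sum_{i'<i}\|y_{i'}\|_1\leq\max E_{i-1}+1\leq l_i$ for $i>1$, the sequence $(y_i)$ is rapidly increasing. Taking for $T$ in (W3) the identity of a large finite closed set, we get
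\begin{equation}\label{plus}
\Big\|\sum_iy_i^+\Big\|\geq\frac{c\,n_j}{2m_j}.
\end{equation}

Let $g=m_j^{-1}ET\sum_if_i'\in W_j$ come from any special string, with codes $l_i'$. Note that $l_1'=l_1$, and let $k$ be largest with $l_k'=l_k$. The initial segments of length $k-1$ of the two strings are similar. So there is $\pi\in\Pi$ with $f_i'=\pi f_i$ for all $i<k$. Also, $l_i'=l_{i'}$ holds exactly when $i=i'\leq k$. We estimate the numbers $|(ETf_i')(y_{i'})|$, each of which is at most $1$.
\begin{itemize}
\item If $l_i'\neq l_{i'}$, the number is at most $1/m_{j+1}=n_j^{-2}$, because $y_{i'}$ is $l_{i'}$-exact and both codes exceed $j$.
\item If $i=i'<k$ and $E_i\subseteq E$, it equals $|(T\pi f_i)(y_i)|\leq2/n_{l_i}\leq1/n_j$.
\item If $i=i'<k$ and $E_i\cap E=\emptyset$, it is $0$.
\end{itemize}
At most three pairs $(i,i')$ remain. Hence $|g(y_I)|\leq5/m_j$ for every interval $I$. For $g\in W_l$ with $l>j$, inequality \eqref{ris} gives $|g(y_I)|\leq3$. By Lemma \ref{basic} with $\theta=m_j^{-2}$,
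\[ \Big\|\sum_iy_i\Big\|\leq\frac{2n_j}{m_j^2}. \]
Comparing this with \eqref{plus} and letting $j\to\infty$, we see that $(z_k)$ is not unconditional.
\end{proof}

\subsection{The diagonal subspace}

Let $X$ be the closed span in $Z$ of the vectors $u_\al=\sum_d2^{-d}e_{(d,\al)}$, $\al<\ka$. It is reflexive and has density $\ka$. We have $1\leq\|u_\al\|\leq2$, and every sequence of distinct $u_\al$ tends to $0$ coordinatewise, hence weakly. So $(u_\al/\|u_\al\|:\al<\ka)$ is weakly null.

Let $Q_d:X\to\ell_{p_d}(\ka)$ send a vector to its $d$-th level. Then $Q_d=2J_dQ_{d+1}$, where $J_d:\ell_{p_{d+1}}(\ka)\to\ell_{p_d}(\ka)$ is the inclusion. Since $J_d$ is strictly singular, so is $Q_d$. Hence the projection onto any finite set of levels is strictly singular on $X$. By the usual perturbation argument, every basic sequence in $X$ has a block basis equivalent to a block sequence of $Z$. By Proposition \ref{noblock}, no basic sequence in $X$ is unconditional. This proves Theorem \ref{lower}. \qed

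\section{Concluding remarks}

Known results on free sets now translate directly into results on Banach spaces. K. J. Devlin and J. B. Paris \cite{DP} proved that $\fr=\ka(\om)$ if $V=L$. By Corollary \ref{gch}, $\nc=\ka(\om)$ in $L$, so Ketonen's bound cannot be lowered in ZFC. (In particular, the bound $\nc\leq\beth_{\om_1}$ announced in the preprint \cite{To} fails in $L$.) P. Koepke \cite{Ko} proved that the free set property of $\aleph_\om$ is equiconsistent with a measurable cardinal, and it can be forced together with GCH from one measurable cardinal \cite{DT}. So this is also the exact consistency strength of the statement that every Banach space of density $\aleph_\om$ contains an unconditional basic sequence.

Some hypothesis on cardinal arithmetic is needed for the equality $\nc=\fr$. Indeed, $\fr\leq2^{\aleph_0}$ is consistent relative to an $\om$-Erd\H{o}s cardinal \cite{LT}, whereas $\nc>2^{\aleph_0}$ by \cite{AT}. When $\fr$ is not a strong limit we have not determined $\nc$, and Corollary \ref{zfc} leaves the following open.

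\begin{question}
Does ZFC prove that $\nc\leq(2^{<\fr})^+$?
\end{question}

\end{document}
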